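\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\vk}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\spec}{\mathrm{Sp}}
\newcommand{\spe}{\mathrm{Sp_{ess}}}
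\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\bk}[2]{\langle #1|#2\rangle}

\title[Essential spectrum of spin chains]
{On the essential spectrum\\ of gapped quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the Hamiltonian of an infinite quantum spin chain with a
bounded finite range interaction, in the representation of a gapped
ground state. Translating the interaction to infinity produces limit
chains with Hamiltonians $H_\vk$, and we suppose that each of them has
only one ground state. We prove that the essential spectrum of $H$
consists of the sums of a point of the spectrum of $H$ and a nonzero
point of the spectrum of some $H_\vk$. For translation invariant chains
we also treat the energy-momentum spectrum: away from the sums of two
excitations it is locally a finite union of analytic bands. Thus a
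unique gapped ground state always carries particles. No small parameter
or integrability is needed, and the AKLT chain is an example. The main
estimate also implies that the gap is stable under small perturbations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spin chains}\label{ss:chains}

Fix integers $q\geq2$ and $r_0\geq1$. Let $\ca$ be the $C^*$-tensor
product of copies of $M_q(\C)$ indexed by $\Z$, let $\ca(Y)$ be the
subalgebra attached to $Y\subset\Z$, and let $\tau_x$ be the translation
by $x$. An element is \emph{local} if it lies in $\ca(Y)$ for a finite
$Y$. An \emph{interaction} is a sequence $h=(h_x)$ of self-adjoint
elements $h_x\in\ca([x,x+r_0])$ with $\|h_x\|\leq1$. For local $a$ we set
$\delta(a)=\sum_x[h_x,a]$; the closure of $\rmi\delta$ generates the
dynamics $\alpha_t$. A state $\omega$ is a \emph{ground state} if
$\omega(a^*\delta(a))\geq0$ for all local $a$. It is \emph{gapped} if for
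some $\gamma>0$
\begin{equation}\label{eq:gap}
\omega(a^*\delta(a))\geq\gamma\big(\omega(a^*a)-|\omega(a)|^2\big)
\quad\text{for all local } a.
\end{equation}
Throughout the paper $\omega$ is a gapped ground state and $\gamma$ is the
best constant in \eqref{eq:gap}. We identify $\ca$ with its image in the
GNS space $\ch$ of $\omega$ and write $\Omega$ for the cyclic vector. The
\emph{Hamiltonian} $H$ is defined by
$\e^{\rmi tH}a\Omega=\alpha_t(a)\Omega$. The \emph{local vectors}
$a\Omega$, with $a$ local, form a core for $H$. By \eqref{eq:gap} we have
$\ker H=\C\Omega$ and $\spec(H)\subset\{0\}\cup[\gamma,\infty)$, and $\ca$
acts irreducibly on $\ch$. See \cite{BR} for these standard facts.

If $h$ and $\omega$ are translation invariant, then
$Ua\Omega=\tau_1(a)\Omega$ defines a unitary $U=\e^{\rmi P}$ commuting with
$H$. Let $\Sigma\subset\R\times\T$, with $\T=\R/2\pi\Z$, be the joint
spectrum of $(H,P)$, and let $\ch(\Delta)$ be the spectral subspace of a
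set $\Delta$. We call $(\lambda,k)\in\Sigma$ a \emph{band point} if there
are open intervals $J\ni\lambda$, $M\ni k$ and finitely many real analytic
functions $E_1,\dots,E_m:M\to J$ such that $(H,P)$ on $\ch(J\times M)$ is
unitarily equivalent to multiplication by $\bigoplus_j(E_j(p),p)$ on
$L^2(M)^m$. The $E_j$ are the dispersion relations of particles. Here is
the case of our results that is quickest to state.

\begin{theorem}\label{th:particle}
Let $h$ be translation invariant, with only one translation invariant
ground state, and assume that this state is gapped. Then every point of
$\Sigma$ with energy in $[\gamma,2\gamma)$ is a band point. In particular,
band points exist.
\end{theorem}

\subsection{Localizations at infinity}

Let $\Z^\dagger$ be the set of free ultrafilters on $\Z$. For any
ultrafilter $\vk$ on $\Z$ we define
\[
h^\vk_y=\lim_{x\to\vk}\tau_{-x}(h_{x+y}),\qquad
\omega_\vk(a)=\lim_{x\to\vk}\omega(\tau_x(a)).
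\]
Inequality \eqref{eq:gap} passes to the limit, so $\omega_\vk$ is a gapped
ground state of $h^\vk$. We denote by $\ch_\vk,\Omega_\vk,H_\vk$ the
associated objects. By analogy with the one-body theory \cite{GI,G}, the
$H_\vk$ with $\vk\in\Z^\dagger$ are called \emph{localizations at
infinity} of $H$. We shall assume one of the following conditions.
\begin{itemize}
\item[(U1)] For each $\vk\in\Z^\dagger$ the interaction $h^\vk$ has only
one ground state.
\item[(U2)] $h$ and $\omega$ are translation invariant, and $h$ has no
other translation invariant ground state.
\end{itemize}

\subsection{Almost local operators}

Set $B_x(r)=[x-r,x+r]$. A bounded family $(a_i)$ in $\ca$ is \emph{centered
at} the points $(x_i)$ if
$\sup_i\dist\big(a_i,\ca(B_{x_i}(r))\big)=O(r^{-\infty})$. A single
element with this property is \emph{almost local}. We also use the norms
\[
\|a\|_x=\|a\|+\sup_{r\geq1}\,r^2\,\dist\big(a,\ca(B_x(r))\big),
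\]
which satisfy $\|ab\|_x\leq C\|a\|_x\|b\|_x$. For a positive functional
$\phi$ on $\ca$ let
\[
\cm_x=\{m=m^*\in\ca\mid m\Omega=0,\ \|m\|_x\leq1\},\qquad
\mu_\phi(x)=\max_{m\in\cm_x}\phi(m).
\]
The set $\cm_x$ is norm compact and symmetric. The number $\mu_\phi(x)$
measures how much $\phi$ is excited near $x$. We write $\mu_u$ when
$\phi=\bk{u}{\cdot\,u}$.

\subsection{Main results}

Our first result bounds the total amount of excitation by the energy. It
plays the part of an elliptic estimate.

\begin{theorem}\label{th:bound}
Assume \textup{(U1)} or \textup{(U2)}. There is $C$ such that for every
normal positive functional $\phi$ on $B(\ch)$
\begin{equation}\label{eq:bound}
\sum_{x\in\Z}\mu_\phi(x)\leq C\,\phi(H).
\end{equation}
\end{theorem}

The essential spectrum is then given by the following formula, in which no
closure is taken.

\begin{theorem}\label{th:ess}
Assume \textup{(U1)}. Then
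\begin{equation}\label{eq:ess}
\spe(H)=\bigcup_{\vk\in\Z^\dagger}
\Big(\spec(H)+\big(\spec(H_\vk)\setminus\{0\}\big)\Big).
\end{equation}
\end{theorem}

For a translation invariant chain the relevant question is at fixed total
momentum. Let $\Sigma'=\Sigma\setminus\{0\}$ and let
$\Sigma_{\mathrm{ess}}$ be the set of points of $\Sigma'$ that are not band
points.

\begin{theorem}\label{th:hvz}
Assume \textup{(U2)}. Then $\Sigma_{\mathrm{ess}}=\Sigma'+\Sigma'$.
\end{theorem}

Theorem \ref{th:particle} follows, since $\gamma\in\spec(H)$ and the
energy is at least $2\gamma$ on $\Sigma'+\Sigma'$.

For elliptic operators, and for $N$-body Hamiltonians with $N$ fixed,
V.~Georgescu \cite{G} proved that the essential spectrum is the union of
the spectra of the localizations at infinity. He built on \cite{GI,LS}; see
also \cite{LaS}, and \cite{HS} for metric measure spaces. That theory needs
a locally compact resolvent. For an infinite chain the operator
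$a(H+1)^{-1}$ with $a$ local is in general not compact, because an
excitation can sit near the support of $a$ while another one escapes. This
is the origin of the summand $\spec(H)$ in \eqref{eq:ess}.

Formulas with such a summand are known for massive field models on Fock
space, by work of J.~Derezi\'nski and C.~G\'erard \cite{DG}, Georgescu
\cite{G2} and J.\,S.~M{\o}ller \cite{Mo}. There the particles and their
number operator are part of the data. When the interaction extends over the
whole space, the existence of particles is itself the problem. As far as we
know, it had been proved only for solvable models, for models with a
conserved particle number, and by perturbative expansions such as
\cite{GJS,Y}. It is a hypothesis in the scattering theory of S.~Bachmann,
W.~Dybalski and P.~Naaijkens \cite{BDN} and in the work of J.~Haegeman et
al.\ \cite{Hae}. Relative bounds like \eqref{eq:bound} are known for
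frustration free interactions with local topological order
\cite{BHM,MZ,NSY2}. For general interactions, D.~Buchholz \cite{Bu} proved a
related bound for the smaller class of energy decreasing operators.

The one deep result that we import is the split property of gapped chains,
which T.~Matsui \cite{Ma} derived from the area law of M.\,B.~Hastings
\cite{H2}. It is stated in the Appendix, together with the locality
estimates we need. Several ideas are borrowed as well. The flip of two
copies of a split system goes back to \cite{DL}, and the filtered energy
density \eqref{eq:e} to \cite{H1,Ki}. Lemma \ref{lm:normal} is a lattice
relative of M.~M\"uger's theorem on the absence of sectors \cite{Mu}. The
limit in Lemma \ref{lm:decay} is modelled on the particle weights of
\cite{BPS} and on Shnol's theorem.

\begin{remark}
Uniqueness cannot be omitted. Take the Ising interaction
$h_x=(1-\sigma^3_x\sigma^3_{x+1})/2$ and the state with all spins up. Then
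$\gamma=2$, and every flipped interval has energy $2$. Hence no $(2,k)$ is
a band point, and \eqref{eq:bound} fails. If $h_0$ is replaced by $h_0/2$,
then $3/2$ is an eigenvalue of infinite multiplicity, while the right hand
side of \eqref{eq:ess} begins at $2$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{th:bound} uses the fact that an interval has only
two boundary points, and we claim nothing in higher dimension. The constant
in \eqref{eq:bound} comes from a compactness argument and is not explicit.
\end{remark}

\section{Proof of Theorem \ref{th:bound}}\label{s:bound}

For a Schwartz function $F$ we write
$\hat F(s)=\int F(t)\e^{\rmi ts}\rmd t$ and
$a^F=\int F(t)\alpha_t(a)\rmd t$, so that $a^F\Omega=\hat F(H)a\Omega$. Fix
a Schwartz function $f\geq0$ with $\hat f(0)=1$ and $\hat f$ supported in
$(-\gamma/2,\gamma/2)$, and set
\begin{equation}\label{eq:e}
e_z=h_z^f-\omega(h_z).
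\end{equation}
The $e_z$ are self-adjoint, centered at $z$, and $e_z\Omega=0$. Since
$\delta$ commutes with $\alpha_t$, we have $\sum_z[e_z,a]=\delta(a)$ for
almost local $a$. Therefore
\begin{equation}\label{eq:He}
Hu=\sum_z e_zu\quad\text{if } u=a\Omega \text{ with } a
\text{ almost local.}
\end{equation}
The same holds in a product of several copies of the chain, with $H$ and
$e_z$ acting on one of them.

Conditions (U1) and (U2) enter only through the next lemma.

\begin{lemma}\label{lm:weak}
There are numbers $\ve_\ell\to0$ such that for all $x$ and all local
vectors $u$
\[
\frac1{2\ell+1}\sum_{z\in B_x(\ell)}\mu_u(z)\leq\ve_\ell\,\bk{u}{Hu}.
\]
\end{lemma}

\begin{proof}
Neither side changes if a multiple of $\Omega$ is added to $u$. So we may
assume $u\perp\Omega$ and $\|u\|=1$. Then $\mu_u\leq1$ and
$\bk{u}{Hu}\geq\gamma$.

An \emph{operation} in a finite interval $Y$ is a finite family $k=(k_i)$ in
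$\ca(Y)$ with $\sum k_i^*k_i=1$. Its work on a state $\phi$ is
\[
w_\phi(k)=\sum_i\phi(k_i^*\delta(k_i))
=\sum_y\phi\Big(\sum_i k_i^*h_yk_i-h_y\Big).
\]
We need two facts.

(a) \emph{If $w_\phi(k)\geq0$ for all operations, then $\phi$ is a ground
state.} Indeed, the unitaries $\e^{\rmi sb}$ with $s\to\pm0$ give
$\phi(\delta(b))=0$ for local $b$. The operation
$(\sqrt s\,a,\sqrt{1-sa^*a})$ then has work
$s\phi(a^*\delta(a))+O(s^2)$.

(b) \emph{If $k^1,\dots,k^N$ are operations in intervals at mutual
distances $>r_0$, then $\sum_jw_u(k^j)\geq-\bk{u}{Hu}$.} Indeed, each $h_y$
meets at most one of the intervals. So the state obtained from $u$ by all
these operations has energy $\bk{u}{Hu}+\sum_jw_u(k^j)$, and $H\geq0$.

Assume (U1) and let $\eta>0$. We claim that there is $r$ with the following
property: if $|z|>r$ and $\phi$ is a state with $\mu_\phi(z)\geq\eta$, then
$w_\phi(k)\leq-1/r$ for some operation $k$ in $B_z(r)$. Otherwise there are
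counterexamples $z_r,\phi_r$, and $m_r\in\cm_{z_r}$ with
$\phi_r(m_r)\geq\eta$. Along a free ultrafilter, $z_r\to\vk\in\Z^\dagger$,
$\phi_r\circ\tau_{z_r}\to\phi$ weakly, and $\tau_{-z_r}(m_r)\to m$ in norm.
By (a), $\phi$ is a ground state of $h^\vk$, so $\phi=\omega_\vk$. But
$\phi(m)\geq\eta$ and $\omega_\vk(m)=0$. This proves the claim.

By the claim and (b), the number of $z\in\Z$ with $\mu_u(z)\geq\eta$ is at
most $C_\eta\bk{u}{Hu}$. The average in the lemma is thus at most
$(\eta/\gamma+C_\eta/\ell)\bk{u}{Hu}$, and $\eta$ is arbitrary.

Assume now (U2), and suppose that the lemma is false. Then there are
$\ve>0$ and, for a sequence of $\ell\to\infty$, vectors $u_\ell$ as above
for which the average of $\mu_{u_\ell}$ over $B_0(\ell)$ is at least
$\ve\bk{u_\ell}{Hu_\ell}$. This average is then at least $\ve\gamma$, and
$\bk{u_\ell}{Hu_\ell}\leq1/\ve$. Let $\phi_\ell$ be the average over
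$z\in B_0(\ell)$ of the states $\bk{u_\ell}{\tau_z(\cdot)u_\ell}$. Given an
operation $k$, split $B_0(\ell)$ into residue classes and apply (b) to the
translates of $k$. This gives $w_{\phi_\ell}(k)\geq-C_k/(\ve\ell)$. Every
limit point of $\phi_\ell$ is therefore a translation invariant ground
state, so $\phi_\ell\to\omega$. If $m_1,\dots,m_N$ is an $\eta$-net of
$\cm_0$, the Schwarz inequality bounds the average of $\mu_{u_\ell}$ by
$\eta+\sum_i\phi_\ell(m_i^2)^{1/2}$. This tends to $\eta$, a contradiction
for $\eta<\ve\gamma$.
\end{proof}

We next construct maps that keep a state on one side of $x$ and continue it
by the ground state on the other side. Let $X_x^-=(-\infty,x]$ and
$X_x^+=(x,\infty)$.

\begin{lemma}\label{lm:cut}
There are unital completely positive maps $\ce_x^\pm:\ca\to\ca$ with the
following properties, uniformly in $x$, in $Y\subset\Z$ and in $a\in\ca(Y)$
with $\|a\|\leq1$.
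\begin{enumerate}
\item If $a\Omega=0$ then $\ce_x^\pm(a)\Omega=0$.
\item The distance from $\ce_x^\pm(a)$ to
$\ca\big((Y\cap X_x^\pm)\cup B_x(r)\big)$ is $O(r^{-\infty})$.
\item Let $Y\cap B_x(r)=\emptyset$. Then $\ce_x^\pm(a)=a+O(r^{-\infty})$ if
$Y\subset X_x^\pm$, and $\ce_x^\pm(a)=\omega(a)+O(r^{-\infty})$ if
$Y\subset X_x^\mp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the split property, $\ch=\ch^-\otimes\ch^+$ with $\ca(X_x^\pm)$ acting on
$\ch^\pm$. Let $\theta_x$ be the unitary involution of $\ch\otimes\ch$ which
exchanges the two copies of $\ch^+$. Set
\[
\Omega_2=\Omega\otimes\Omega,\qquad H_2=H\otimes1+1\otimes H,\qquad
h_{2,y}=h_y\otimes1+1\otimes h_y .
\]
In the sum $v_x=\sum_y(\theta_xh_{2,y}\theta_x-h_{2,y})$ only the terms
meeting both half-lines are nonzero. The operators $\theta_xH_2\theta_x$ and
$H_2+v_x$ implement the same dynamics of the irreducible algebra
$\ca\otimes\ca$, so they differ by a constant. Conjugating once more by
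$\theta_x$ and using $\theta_xv_x\theta_x=-v_x$, we see that this constant is
zero. Define
\[
a_x=\int f(t)\,\e^{\rmi t(H_2+v_x)}\e^{-\rmi tH_2}\rmd t\in\ca\otimes\ca .
\]
These are contractions, centered at $x$ by \S\ref{ss:LR}. The operators
$\hat f(H_2)$ and $\hat f(H_2+v_x)$ are the projections onto $\Omega_2$ and
$\theta_x\Omega_2$. Hence
\[
a_x\Omega_2=s_x\theta_x\Omega_2,\qquad a_x^*\theta_x\Omega_2=s_x\Omega_2,
\qquad s_x=\bk{\Omega_2}{\theta_x\Omega_2}=\tr\rho_x^2>0,
\]
where $\rho_x$ is the reduced density matrix of $\Omega$ on $\ch^+$. As $x$
tends to an ultrafilter $\vk$, the number
$s_x^2=(\omega\otimes\omega)(a_x^*a_x)$ tends to the corresponding number
for $(h^\vk,\omega_\vk)$ at the point $0$. The latter is positive, because
$\omega_\vk$ is gapped and hence split. Thus $s=\inf_xs_x>0$.

Let $g(t)=\min(s^{-1},t^{-1/2})$ and
\[
k_{x,1}=a_x\,g(a_x^*a_x),\qquad k_{x,2}=(1-s^{-2}a_x^*a_x)_+^{1/2}.
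\]
These families are centered at $x$ by \S\ref{ss:LR}, and
$\sum_ik_{x,i}^*k_{x,i}=1$. Since $a_x^*a_x\Omega_2=s_x^2\Omega_2$, we have
\begin{equation}\label{eq:k}
k_{x,1}\Omega_2=\theta_x\Omega_2,\qquad k_{x,2}\Omega_2=0 .
\end{equation}
Put
\[
\ce_x^-(a)=(\mathrm{id}\otimes\omega)
\Big(\sum_ik_{x,i}^*\,\theta_x(a\otimes1)\theta_x\,k_{x,i}\Big),
\]
and define $\ce_x^+$ in the same way with $1\otimes a$ in place of
$a\otimes1$. Property (1) follows from \eqref{eq:k}. The operator
$\theta_x(a\otimes1)\theta_x$ lives on $Y\cap X_x^-$ in the first copy and on
$Y\cap X_x^+$ in the second. Replacing the $k_{x,i}$ by approximations
supported in $B_x(r)$ gives (2) and (3) for $\ce_x^-$. The case of $\ce_x^+$
is symmetric.
\end{proof}

For an interval $I=(x,y]$ we set $\ce_I=\ce_x^+\circ\ce_y^-$. By Lemma
\ref{lm:cut}, for $\|a\|\leq1$,
\begin{gather}
\dist\big(\ce_I(a),\ca([x-r,y+r])\big)=O(r^{-\infty}),\label{eq:range}\\
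\ce_I(a)=a+O(r^{-\infty})\quad\text{if }a\in\ca((x+r,y-r)).\label{eq:id}
\end{gather}

\begin{lemma}\label{lm:HI}
The series $H_I=\sum_z\ce_I(e_z)$ converges in norm and
\begin{equation}\label{eq:HI}
H_I=\sum_{z\in I}e_z+b_I+b_I',\qquad b_I\in C\cm_x,\quad b'_I\in C\cm_y,
\end{equation}
with $C$ independent of $I$. If $a=a^*\in\ca$ and $a\leq tH$ with $t>0$, then
$\ce_I(a)\leq tH_I$. In particular $H_I\geq0$.
\end{lemma}

\begin{proof}
Let $(m_z)$ be any self-adjoint family centered at $z$ with $m_z\Omega=0$,
and let $n_{x,z}=\ce_x^\pm(m_z)-1_{X_x^\pm}(z)m_z$. These operators
annihilate $\Omega$. Approximate $m_z$ in a ball of radius $|z-x|/3$ and use
Lemma \ref{lm:cut}(3) together with $\omega(m_z)=0$. This gives
$\|n_{x,z}\|=O(|z-x|^{-\infty})$. For $r\geq2|z-x|$, Lemma \ref{lm:cut}(2)
shows that $n_{x,z}$ is within $O(r^{-\infty})$ of $\ca(B_x(r))$. Hence
\[
\dist\big(n_{x,z},\ca(B_x(r))\big)=O\big((r+|z-x|)^{-\infty}\big)
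\quad\text{for all }r\geq1 .
\]
So the sums of the $n_{x,z}$ over arbitrary sets of $z$ form a family
centered at $x$. Applied to $\ce_y^-$, this gives the term
$b'_I=\sum_z(\ce_y^-(e_z)-1_{z\leq y}e_z)$, centered at $y$. Applied to
$\ce_x^+$, it gives
\[
b_I=\sum_{z\leq y}\big(\ce_x^+(e_z)-1_{z>x}e_z\big)+\ce_x^+(b_I')-b'_I,
\]
centered at $x$. This proves the convergence and \eqref{eq:HI}.

Let $u$ be a local vector and $\psi=\bk{u}{\ce_I(\cdot)u}$. By construction,
$\psi$ is the restriction to one factor of a sum of four vector functionals
of $\ch^{\otimes3}$. The vectors have the form $A\Omega^{\otimes3}$ with $A$
almost local, because conjugation by a flip preserves almost locality and
$\theta_x\Omega_2=k_{x,1}\Omega_2$. Thus \eqref{eq:He} gives
$\psi(H)=\sum_z\psi(e_z)=\bk{u}{H_Iu}$. The inequality
$\psi(a)\leq t\psi(H)$ is the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bound}]
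Let $u=c\Omega$ with $c$ local. For $m\in\cm_z$ we have $mu=[m,c]\Omega$, so
$\mu_u(z)=O(z^{-2})$ and $S=\sum_z\mu_u(z)$ is finite. Choose $m_z\in\cm_z$
with $\bk{u}{m_zu}=\mu_u(z)$. The constants $C$ below do not depend on $u$,
on $x$, or on the integer $\ell\geq1$. For $j\geq0$ set
\[
R_j=4^{j+1}\ell,\qquad I_j=I_j(x)=(x-R_j,x+R_j],
\]
\[
m^{(0)}=\frac1{2\ell+1}\sum_{z\in B_x(\ell)}m_z,\qquad
m^{(j+1)}=m^{(j)}-\ce_{I_j}(m^{(j)}).
\]
These operators are self-adjoint, annihilate $\Omega$, and satisfy
$\|m^{(j)}\|\leq2^j\leq R_j$. We have
$m^{(j)}=m^{(0)}-\sum_{i<j}\ce_{I_i}(m^{(i)})$, and $R_i\leq R_j/4$ for
$i<j$. By \eqref{eq:range}, $m^{(j)}$ is therefore within $CR_j^{-2}$ of
$\ca(B_x(R_j/2))$. Then \eqref{eq:id} gives $\|m^{(j+1)}\|\leq CR_j^{-2}$.
Consequently
\[
m^{(0)}=\sum_{j\geq0}\ce_{I_j}(m^{(j)}).
\]
Lemma \ref{lm:weak} gives $m^{(0)}\leq\ve_\ell H$. For $j\geq1$ the gap
gives $m^{(j)}\leq\gamma^{-1}\|m^{(j)}\|H$. By Lemma \ref{lm:HI},
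\begin{equation}\label{eq:dom}
\frac1{2\ell+1}\sum_{z\in B_x(\ell)}m_z
\leq\ve_\ell H_{I_0(x)}+C\sum_{j\geq1}R_j^{-2}H_{I_j(x)} .
\end{equation}
On the other hand, \eqref{eq:He} and \eqref{eq:HI} imply
\[
\sum_x\bk{u}{H_{I_j(x)}u}\leq2R_j\bk{u}{Hu}+CS .
\]
The coefficient of $S$ here does not depend on $R_j$. Take the expectation
of \eqref{eq:dom} in $u$ and sum over $x$:
\[
S\leq C(1+\ell\ve_\ell)\bk{u}{Hu}+C(\ve_\ell+\ell^{-2})S .
\]
For large $\ell$ the last term is at most $S/2$. This proves
\eqref{eq:bound} for local vectors. It means that $\sum_zm_z\leq CH$ on a
core, for every finite family $m_z\in\cm_z$, and the general case follows.
\end{proof}

From \eqref{eq:He}, \eqref{eq:bound} and density in the form norm we get
\begin{equation}\label{eq:sum}
\phi(H)=\sum_z\phi(e_z)\leq\sum_z\phi(d_z^2),\qquad d_z=|e_z|^{1/2},
\end{equation}
for every normal positive $\phi$ with $\phi(H)<\infty$, the series being
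absolutely convergent. The $d_z$ are centered at $z$ and annihilate
$\Omega$.

\section{Proof of Theorem \ref{th:ess}}\label{s:ess}

The two lemmas of this section are also used for Theorem \ref{th:hvz}. So
let $G=\R$ and $V(t)=\e^{\rmi tH}$ under (U1), or $G=\R\times\Z$ and
$V(t,x)=\e^{\rmi tH}U^x$ under (U2). The dual group is written additively,
and $\chi(g)$ is the value of a character. We denote by $\Sigma$ the
spectrum of $V$, and by $\Sigma'_\vk$ the spectrum of the analogous group
$V_\vk$ with the point $0$ removed. For a Schwartz function $F$ on $G$ we set
\[
\hat F(\chi)=\int F(g)\chi(g)\rmd g,\qquad
a^F=\int F(g)V(g)aV(-g)\rmd g .
\]

Fix a free ultrafilter $\cu$ on $\N$, a sequence of integers $x_n$ (with
$x_n=0$ if $G=\R\times\Z$), and a Hilbert space $\cl$. Let $\vk$ be the image
of $\cu$ under $n\mapsto x_n$. Operators on $\ch$ act on $\ch\otimes\cl$
through the first factor. Recall that the ultrapower of $\ch\otimes\cl$
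consists of the bounded sequences, with scalar product
$\lim_\cu\bk{v_n}{v'_n}$, modulo null vectors. In it, let $\cg$ be the
closure of the set of sequences with $v_n=1_{[0,E]}(H)v_n$ for some $E$
independent of $n$. We define
\[
\hat V(g)(v_n)=(V(g)v_n),\qquad \pi(c)(v_n)=(\tau_{x_n}(c)v_n).
\]
Then $\hat V$ is a strongly continuous group on $\cg$, with spectrum in
$\Sigma$. Its zero energy projection acts termwise as the projection onto
$\Omega\otimes\cl$. The operator $\pi(c)$ leaves $\cg$ invariant, since the
$\tau_{x_n}(c)$ are approximated uniformly in $n$ by $\tau_{x_n}(c)^F$ with
$\hat F$ compactly supported. By \S\ref{ss:LR}, $\hat V$ implements in $\pi$
the dynamics of $h^\vk$.

\begin{lemma}\label{lm:normal}
We may identify $\cg=\ch_\vk\otimes\ck$ so that $\pi(c)=c\otimes1$ and
$\hat V=V_\vk\otimes V'$, for some unitary group $V'$ on a Hilbert space
$\ck$.
\end{lemma}

\begin{proof}
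Let $v_n$ be unit vectors with spectral support in $[0,E]$, let $\phi_n$ be
their states, and let $\phi=\lim_\cu\phi_n\circ\tau_{x_n}$. By Theorem
\ref{th:bound}, the function $\mu(z)=\lim_\cu\mu_{\phi_n}(x_n+z)$ is
summable.

Let $c=c^*\in\ca((2R,R'))$ with $\|c\|\leq1$, and $c_n=\tau_{x_n}(c)$. The
gap and the Schwarz inequality give
$\pm(c_n-\omega(c_n))-\eta\leq C\eta^{-1}H$ for $0<\eta<1$. Apply Lemma
\ref{lm:HI} with $I=x_n+(R,R'+R]$, evaluate in $\phi_n$, and use
\eqref{eq:id} and \eqref{eq:HI}. In the limit we obtain
\[
|\phi(c)-\omega_\vk(c)|\leq\eta+CR^{-1}+C\eta^{-1}\sum_{z\geq R}\mu(z).
\]
The bound does not depend on $R'$. So the norm of $\phi-\omega_\vk$ on
$\ca(X^+_{2R})$ tends to zero as $R\to\infty$.

On $\ca(X_0^+)$ write $\phi=\phi'+\phi''$, where $\phi'$ is normal for the
representation on $\ch_\vk$ and $\phi''$ is disjoint from it. The algebra
$\ca(X_0^+)$ is the tensor product of $\ca(X_{2R}^+)$ with a matrix algebra,
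so both properties persist on $\ca(X^+_{2R})$. Hence $\|\phi''\|$ is at most
the norm just estimated, and $\phi''=0$. The left half-line is treated in the
same way.

The sequences $(v_n)$ considered span a dense subspace of $\cg$. By the split
property of $\omega_\vk$, the restrictions of $\pi$ to $\ca(X_0^\pm)$ are thus
multiples of the irreducible representations on $\ch_\vk^\pm$. Their ranges
commute, so $\pi$ is a multiple of the representation on
$\ch_\vk^-\otimes\ch_\vk^+=\ch_\vk$. Finally,
$\hat V(g)(V_\vk(-g)\otimes1)$ commutes with $\pi(\ca)$, so it has the form
$1\otimes V'(g)$.
\end{proof}

Let $\Pi$ be the projection of $\cg$ onto $\Omega_\vk\otimes\ck$. It commutes
with $\hat V$. The next lemma removes from an approximate eigenvector the
excitation found near $x_n$. That excitation may be present with very small
probability, so we allow the norms $\|u_n\|$ to be unbounded.

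\begin{lemma}\label{lm:decay}
Let $\chi$ be a character of $G$ and let $u_n\in\ch\otimes\cl$ satisfy
\begin{gather*}
\sup_n\mu_{u_n}(x_n)<\infty,\qquad\inf_n\|d_{x_n}u_n\|>0,\\
\int_G(1+|g|)^{-6}\mu_{(V(g)-\chi(g))u_n}(x_n)\rmd g\to0 .
\end{gather*}
Then there is a local $c$ such that $\psi=(\tau_{x_n}(c)d_{x_n}u_n)$ belongs
to $\cg$, $\Pi\psi\neq0$, and the spectral support of $\Pi\psi$ for $\hat V$
is contained in $\Sigma\cap(\chi-\Sigma'_\vk)$.
\end{lemma}

\begin{proof}
Call a sequence $a=(a_n)$ \emph{admissible} if it is centered at $(x_n)$ and
$a_n\Omega=0$. Then $\|a_nv\|^2\leq C\mu_v(x_n)$ for every vector $v$, so
$\Psi(a)=(a_nu_n)$ is a bounded sequence. The sequences $a^F=(a_n^F)$ and
$(|a_n|^{1/2})$ are admissible too, by \S\ref{ss:LR}. We have
\[
V(g)a_nV(-g)u_n=\chi(-g)V(g)a_nu_n+V(g)a_n\big(V(-g)-\chi(-g)\big)u_n .
\]
Integrating against $F$ and using the third hypothesis, we get
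\begin{equation}\label{eq:cov}
a_n^Fu_n=\int F(g)\chi(-g)V(g)a_nu_n\rmd g+o(1).
\end{equation}
In particular $\Psi(a^F)\in\cg$ if $\hat F$ has compact support. Such $F$ can
be chosen with $\sup_n\|a_n^F-a_n\|_{x_n}$ arbitrarily small, so
$\Psi(a)\in\cg$.

The vector $(d_{x_n}u_n)$ is nonzero, and local vectors are dense in
$\ch_\vk$. Hence there is a local $c$ such that $\Pi\psi\neq0$, where
$\psi=\Psi(a)$ and $a_n=\tau_{x_n}(c)d_{x_n}$.

Let $\hat F$ vanish on $-\Sigma'_\vk$, and put $b=a^F$. We denote by
$a_\infty$ and $b_\infty$ the norm limits along $\cu$ of $\tau_{-x_n}(a_n)$
and $\tau_{-x_n}(b_n)$. Since $\omega(a_n)=0$, the vector
$a_\infty^*\Omega_\vk$ is orthogonal to $\Omega_\vk$. Therefore
\[
b_\infty^*\Omega_\vk
=\int\overline{F(g)}\,V_\vk(g)a_\infty^*\Omega_\vk\rmd g=0 .
\]
Let $\xi=(\xi_n)\in\Pi\cg$. By the polar decomposition,
\[
|\bk{\xi_n}{b_nu_n}|\leq\big\||b_n^*|^{1/2}\xi_n\big\|\,
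\big\||b_n|^{1/2}u_n\big\| .
\]
The second factor is bounded. The first tends to
$\|\pi(|b_\infty^*|^{1/2})\xi\|=0$. Thus $\Pi\Psi(b)=0$, and \eqref{eq:cov}
gives $\int F(g)\chi(-g)\hat V(g)\Pi\psi\rmd g=0$. As this holds for all such
$F$, the spectral support of $\Pi\psi$ lies in $\chi-\Sigma'_\vk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ess}]
Let $\vk\in\Z^\dagger$ and $a\in\ca$. The weak limit of $\tau_x(a)$ as
$x\to\vk$ commutes with $\ca$, so it is the scalar $\omega_\vk(a)$. It follows
that
\begin{equation}\label{eq:cluster}
\lim_{x\to\vk}\|b\,\tau_x(a)\Omega\|=\|b\Omega\|\,\|a\Omega_\vk\|
\qquad(a,b\in\ca).
\end{equation}
Let $\lambda\in\spec(H)$, $0\neq\nu\in\spec(H_\vk)$ and $\ve>0$. Choose local
$a,b$ with $\omega_\vk(a)=0$ such that $b\Omega$ and $a\Omega_\vk$ are unit
vectors, $\|(H-\lambda)b\Omega\|<\ve$, and $\|(H_\vk-\nu)a\Omega_\vk\|<\ve$.
The vectors $\xi_x=b\,\tau_x(a)\Omega$ tend weakly to zero and their norms
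tend to one. By the Leibniz rule for $\delta$ and \eqref{eq:cluster},
$\lim\|(H-\lambda-\nu)\xi_x\|\leq2\ve$. Hence $\lambda+\nu\in\spe(H)$.

Conversely, let $\lambda\in\spe(H)$. Choose unit vectors $u_n$ tending weakly
to zero, with spectral support in $[\lambda-1/n,\lambda+1/n]$. We take
$\cl=\C$.

We first show that some of the energy goes to infinity. Lemma
\ref{lm:normal} with $x_n=0$ gives $\cg=\ch\otimes\ck$, and $\hat V$ has
generator $H\otimes1+1\otimes K$. This generator has its spectrum in
$\{0\}\cup[\gamma,\infty)$, and its kernel is spanned by the constant sequence
$\Omega$. So $K\geq\gamma$ on $(\ker K)^\perp$, and $\ch\otimes\ker K$ is the
space of constant sequences. The vector $u=(u_n)$ is orthogonal to that space
and has energy $\lambda$. By \eqref{eq:sum},
\[
\sum_z\lim_\cu\bk{u_n}{e_zu_n}=\bk{u}{(H\otimes1)u}\leq\lambda-\gamma,
\qquad\text{while}\quad\sum_z\bk{u_n}{e_zu_n}\to\lambda .
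\]
After passing to a subsequence, we thus have $R_n\to\infty$ with
\[
\sum_{|z|>R_n}\|d_zu_n\|^2\geq\gamma/2 .
\]

We now select a point where this energy can be found. Set
\[
\beta_n(z)=\mu_{u_n}(z)
+n^2\int(1+|t|)^{-6}\mu_{(\e^{\rmi tH}-\e^{\rmi t\lambda})u_n}(z)\rmd t .
\]
By Theorem \ref{th:bound}, $\sum_z\beta_n(z)$ is bounded in $n$. So there are
points $x_n$ with $|x_n|>R_n$, $d_{x_n}u_n\neq0$ and
$\beta_n(x_n)\leq C\|d_{x_n}u_n\|^2$. Lemma \ref{lm:decay} applies to these
points and to the vectors $u_n/\|d_{x_n}u_n\|$. It shows that $\spec(H)$ meets
$\lambda-\Sigma'_\vk$, and here $\vk\in\Z^\dagger$.
\end{proof}

\section{Proof of Theorem \ref{th:hvz}}\label{s:hvz}

In this section (U2) holds and $G=\R\times\Z$.

\begin{lemma}\label{lm:easy}
$\Sigma'+\Sigma'\subset\Sigma_{\mathrm{ess}}$.
\end{lemma}

\begin{proof}
Let $\chi_1,\chi_2\in\Sigma'$ and let $\Delta$ be a bounded neighborhood of
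$\chi_1+\chi_2$. Choose $b_j=c_j^{F_j}$ with $c_j$ local, $\hat F_j$ supported
close to $\chi_j$, and $b_j\Omega\neq0$. Then $b_j^*\Omega=0$, and the vectors
$\xi_y=b_1\tau_y(b_2)\Omega$ belong to $\ch(\Delta)$. As $y\to\infty$ they tend
weakly to zero, while
$\|b_1^*\xi_y\|\to\|b_1^*b_1\Omega\|\,\|b_2\Omega\|\neq0$ by
\eqref{eq:cluster}. Thus $\chi_1+\chi_2\in\Sigma'$, and $b_1^*$ is not compact
on $\ch(\Delta)$.

If $\chi_1+\chi_2$ were a band point, some such $\ch(\Delta)$ would embed
isometrically in $\ell^2(\Z)^m$, with $U$ acting as the shift. Projecting the
standard basis gives a Parseval frame $(U^x\eta_j)_{x\in\Z,j\leq m}$ of
$\ch(\Delta)$. By Theorem \ref{th:bound},
$\sum_{j,x}\|b_1^*U^x\eta_j\|^2<\infty$. So $b_1^*$ would be Hilbert--Schmidt
on $\ch(\Delta)$, a contradiction.
\end{proof}

From now on $\chi=(\lambda,k)$ is a point of $\Sigma'$ outside
$\Sigma'+\Sigma'$.

\begin{lemma}\label{lm:frame}
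There are an open box $\Delta=J\times M\ni\chi$ with $J\subset(0,\infty)$, and
local vectors $\xi_j=c_j\Omega$, $1\leq j\leq N$, such that
\begin{equation}\label{eq:frame}
\|u\|^2\leq\sum_{j=1}^N\sum_{x\in\Z}|\bk{U^x\xi_j}{u}|^2
\qquad\forall u\in\ch(\Delta).
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. The local elements have a countable basis, and the $c_j$ may be
rescaled. So there are boxes $\Delta_n$ shrinking to $\chi$ and unit vectors
$u_n\in\ch(\Delta_n)$ such that
\begin{equation}\label{eq:dark}
\sum_x|\bk{U^xb\Omega}{u_n}|^2\to0
\end{equation}
for every local $b$. Choose $F$ with $\hat F=1$ near $\chi$ and $\hat F$
supported at positive energies. For almost local $b$, the element
$b'=(b^F)^*$ annihilates $\Omega$ and $\|b'\|_0\leq C\|b\|_0$. For large $n$
we have $|\bk{U^xb\Omega}{u_n}|\leq\|\tau_x(b')u_n\|$. By Theorem
\ref{th:bound}, the sum in \eqref{eq:dark} is then at most $C\|b\|_0^2$. So
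\eqref{eq:dark} extends by approximation to all almost local $b$.

Take $\cl=\ell^2(\Z)$ and
$\tilde u_n=(U^{-x}u_n)_{|x|\leq L_n}\in\ch\otimes\cl$. By \eqref{eq:sum} we
can choose $L_n$ so that
\[
\|d_0\tilde u_n\|^2=\sum_{|x|\leq L_n}\|d_xu_n\|^2\geq\gamma/2 .
\]
Theorem \ref{th:bound} gives $\mu_{\tilde u_n}(0)\leq\sum_x\mu_{u_n}(x)\leq C$.
In the same way it gives
\[
\mu_{(V(g)-\chi(g))\tilde u_n}(0)\leq C|g|^2(\mathrm{diam}\,\Delta_n)^2 .
\]
So Lemma \ref{lm:decay} provides $\psi=(cd_0\tilde u_n)$ with $\Pi\psi\neq0$.
The spectral support of $\Pi\psi$ lies in $\Sigma\cap(\chi-\Sigma')$, which is
$\{0\}$ because $\chi\notin\Sigma'+\Sigma'$. Since $\Pi$ commutes with
$\hat V$, the zero energy component of $\psi$ is nonzero. But its squared norm
is $\lim_\cu\sum_{|x|\leq L_n}|\bk{U^xd_0c^*\Omega}{u_n}|^2$, which vanishes
by \eqref{eq:dark}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hvz}]
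It remains to show that $\chi$ is a band point. Consider the $N\times N$
matrix
\[
\Gamma_{ij}(t,x)=\omega\big([c_i^*,\alpha_t\tau_x(c_j)]\big).
\]
It is bounded, and by \eqref{eq:LR} it is $O(\e^{v|t|-|x|})$. Hence
\begin{equation}\label{eq:Gamma}
|\Gamma(t,x)|\leq C\e^{\beta(v|t|-|x|)}\qquad(0\leq\beta\leq1).
\end{equation}
If $F$ is a function on $\R$ with $\hat F\in C_c^\infty(0,\infty)$, then
$\bk{\xi_i}{\hat F(H)U^x\xi_j}=\int F(t)\Gamma_{ij}(t,x)\rmd t$, which decays
rapidly in $x$. The formula
\[
\int\hat F\rmd\nu_p=\Big(\sum_x\e^{-\rmi px}
\bk{\xi_i}{\hat F(H)U^x\xi_j}\Big)_{ij}
\]
therefore defines positive matrix measures $\nu_p$ on $(0,\infty)$, vaguely
continuous in $p$. At positive energies, the joint spectral measure of the
$\xi_j$ is $\mathrm{d}\nu_p(E)\rmd p/2\pi$.

\emph{Isolation.} Apply \eqref{eq:frame} to the projection of
$\sum_j\zeta_j\xi_j$ onto $\ch(B\times M')$, where $\zeta\in\C^N$,
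$B\subset J$ is an interval, and $M'\subset M$ is a Borel set. Parseval's
identity gives
\begin{equation}\label{eq:atoms}
\nu_p(B)\leq\nu_p(B)^2\quad\text{for almost every }p\in M .
\end{equation}
So the nonzero eigenvalues of $\nu_p(B)$ are at least $1$. Using intervals
with rational ends, we see that for almost every $p$ the restriction of
$\tr\nu_p$ to $J$ is a locally finite sum of atoms of mass at least $1$. This
property is closed under vague limits, so it holds for every $p\in M$.

Choose $\eta>0$ such that $[\lambda-3\eta,\lambda+3\eta]$ lies in $J$ and
contains no atom of $\nu_k$ other than $\lambda$. For $p$ near $k$, the mass
of $\tr\nu_p$ in $\eta\leq|E-\lambda|\leq2\eta$ is less than $1$, hence zero.
We shrink $M$ so that this holds for all $p\in M$, and replace $J$ by
$(\lambda-3\eta/2,\lambda+3\eta/2)$.

\emph{Analyticity.} Let $A_l(p)=\int_JE^l\rmd\nu_p(E)$ for $l=0,1$. By
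\eqref{eq:Gamma}, the functions
\[
\Phi^\pm(z,p)=\pm\sum_x\int_{\pm t<0}\e^{-\rmi tz-\rmi px}\,\Gamma(t,x)\rmd t
\]
are holomorphic for $\pm\mathrm{Im}\,z>2v|\mathrm{Im}\,p|$,
$|\mathrm{Im}\,p|<1/2$, with polynomial bounds near the real points. At
positive energies, the difference of their boundary values is $2\pi\nu_p$,
which vanishes near the two points $(\lambda\pm3\eta/2,k)$. By the edge of the
wedge theorem \cite[\S2.5]{SW}, they combine into one function $\Phi$,
holomorphic in a complex neighborhood of $\{|z-\lambda|=3\eta/2\}\times\{k\}$.
For real $p$ near $k$, the matrix $A_l(p)$ is a constant multiple of the
integral of $z^l\Phi(z,p)$ over this circle. After shrinking $M$ again, $A_0$
and $A_1$ are real analytic on $M$.

\emph{Conclusion.} By \eqref{eq:atoms} and continuity, the spectrum of
$A_0(p)$ avoids $(0,1)$. So $A_0$ has constant rank $m$, and $A_0^{-1/2}$,
extended by zero on the kernel, is analytic. To a bounded function
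$\zeta:M\to\C^N$ associate the vector
\[
u=\sum_j\zeta_j(P)1_{J\times M}(H,P)\xi_j .
\]
These vectors are dense in $\ch(J\times M)$ by \eqref{eq:frame}, and
\[
\bk{u}{H^lu}=\int_M\bk{\zeta(p)}{A_l(p)\zeta(p)}\frac{\mathrm{d}p}{2\pi}
\qquad(l=0,1).
\]
Hence $u\mapsto A_0^{1/2}\zeta$ identifies $\ch(J\times M)$ with the $L^2$
sections of the range of $A_0$. Under this identification $P$ is
multiplication by $p$, and $H$ is multiplication by the analytic Hermitian
matrix $A_0^{-1/2}A_1A_0^{-1/2}$. By Rellich's theorem
\cite[Ch.~II, \S6]{Ka}, such a matrix is diagonalized by an analytic unitary,
with analytic eigenvalues. These are $E_1,\dots,E_m$.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{Magnons}

In the AKLT chain $q=3$, and $h_x$ is the projection onto total spin $2$ at
the sites $x,x+1$. There is only one state with $\omega(h_x)=0$ for all $x$,
and it is gapped \cite{AKLT}. Translation invariant ground states minimize the
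energy per site \cite[\S6.2.7]{BR}, so (U2) holds. By \cite{FNW}, the same
argument applies to the parent interaction, of large enough range, of any
injective matrix product state.

\begin{corollary}\label{co:aklt}
Assume \textup{(U2)}; for example, take the AKLT chain. Then the part of
$\Sigma'$ with energy below $2\gamma$ is not empty and is locally a finite
union of isolated analytic bands of finite multiplicity. The operator $H$ has
no singular continuous spectrum below $2\gamma$.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{th:particle}; the bands may cross each
other, and ``isolated'' means separated from the rest of $\Sigma$. For the
second, an analytic function $E_j$ is either constant or has a discrete set of
critical points. So each band contributes either an eigenvalue or absolutely
continuous spectrum.
\end{proof}

\subsection{Impurities and interfaces}

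Let $\gamma_\vk$ be the gap of $H_\vk$. Under (U1), Theorem \ref{th:ess} gives
\[
\inf\spe(H)=\min_{\vk\in\Z^\dagger}\gamma_\vk .
\]
The minimum is attained because the left hand side of \eqref{eq:ess} is
closed. For instance, suppose that $\tau_{-x}(h_x)$ converges as
$x\to\pm\infty$, at any speed, and that each of the two limit interactions has
only one ground state. If $H_\pm$ are their Hamiltonians, then
\[
\spe(H)=\spec(H)+\big((\spec(H_-)\cup\spec(H_+))\setminus\{0\}\big).
\]
Below the smaller of the two bulk gaps, the spectrum of $H$ thus consists of
isolated eigenvalues of finite multiplicity.

\subsection{Stability of the gap}

A relative bound implies stability of the gap, by an argument due to
S.~Bravyi, M.\,B.~Hastings and S.~Michalakis \cite{BHM}; see \cite{NSY2} for
infinite volume. With Theorem \ref{th:bound}, that argument applies to chains
that are not frustration free.

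\begin{corollary}\label{co:stable}
Assume \textup{(U1)} or \textup{(U2)}. There is $s_*>0$ such that for every
interaction $h'$ and $0\leq s\leq s_*$, the chain $h+sh'$ has a ground state
with gap at least $\gamma/2$.
\end{corollary}

\begin{proof}
Inequality \eqref{eq:gap} passes to weak limits. It is therefore enough to
treat the case where finitely many $h'_x$ are nonzero, with $s_*$ independent
of their number. Let $W=\sum_xh'_x$ and $H_s=H+sW$, with dynamics
$\alpha^s_t$. Let $[0,s_1]\subset[0,1]$ be the largest interval on which the
bottom $\lambda_s$ of $\spec(H_s)$ is a simple eigenvalue with gap at least
$\gamma/2$.

We use the spectral flow \cite{HW,BMNS}. Set
$f_1(t)=1_{t>0}-\int_{-\infty}^tf$ and $D_s=\int f_1(t)\alpha_t^s(W)\rmd t$.
Let $T_s$ solve $T_s'=\rmi D_sT_s$ with $T_0=1$. An integration by parts gives
\[
\frac{\mathrm{d}}{\mathrm{d}s}\,T_s^*H_sT_s=\sum_xT_s^*n_{s,x}T_s,\qquad
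n_{s,x}=\int f(t)\alpha^s_t(h'_x)\rmd t .
\]
For $s\leq s_1$ each $n_{s,x}$ commutes with the ground state projection of
$H_s$. So the ground state of $T_s^*H_sT_s$ remains $\Omega$, and $\Omega$ is
an eigenvector of each $T_s^*n_{s,x}T_s$. By \S\ref{ss:LR} these operators are
centered at $x$, uniformly in $h'$ and $s$. Up to additive constants, they thus
belong to $C\cm_x$. Theorem \ref{th:bound} gives
\[
T_s^*(H_s-\lambda_s)T_s\geq(1-Cs)H ,
\]
where we may take $C\geq1$. The gap is continuous in $s$, so $s_1\geq1/(2C)$.
\end{proof}

\section{Appendix}\label{s:app}

\subsection{Locality}\label{ss:LR}

We use the Lieb--Robinson bound in the following form \cite{NSY}. There are
$C,v$, depending only on the range and on a bound for the interaction, such
that
\begin{equation}\label{eq:LR}
\dist\big(\alpha_t(a),\ca(B_x(\rho+r))\big)\leq C(1+\rho)\|a\|\,\e^{v|t|-r}
\quad\text{for }a\in\ca(B_x(\rho)).
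\end{equation}
Moreover, $\alpha_t(a)$ depends continuously in norm on the interaction, for
termwise convergence. In particular $\tau_{-x}\alpha_t\tau_x$ converges
strongly to the dynamics of $h^\vk$ as $x\to\vk$. We list the consequences used
above.

\begin{enumerate}
\item If $F$ is a Schwartz function, then $a\mapsto a^F$ preserves centered
families and $\|a^F\|_x\leq C_F\|a\|_x$. To see this, approximate $a$ in
$B_x(r/2)$ and split the integral at $|t|=r/4v$. If $F$ runs through the
dilations of an approximate identity, then $\|a^F-a\|_x\to0$ uniformly on a
centered family.

\item The unitary $\Theta(t)=\e^{\rmi t(H_2+v_x)}\e^{-\rmi tH_2}$ solves
$\Theta'=\rmi\Theta\,(\alpha_t\otimes\alpha_t)(v_x)$. By \eqref{eq:LR} it is
within $C\e^{v|t|-r}$ of an operator supported in $B_x(r)$. So its integral
against $f$ is centered at $x$.

\item A H\"older continuous function $\varphi$ preserves self-adjoint centered
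families. Indeed, if $\beta$ is its exponent, mollification at scale $\eta$
gives $\|\varphi(a)-\varphi(b)\|\leq C(\eta^\beta+\eta^{-3}\|a-b\|)$ for $a,b$
in a bounded set. Products and adjoints also preserve centered families.

\item Let $D_s=\sum_xD_{s,x}$ be a finite sum of self-adjoint terms centered at
$x$, uniformly in $s\in[0,1]$. Then conjugation by the evolution generated by
$D_s$ preserves centered families, with bounds independent of the number of
terms. This is the Lieb--Robinson bound for time dependent, rapidly decaying
interactions \cite{BMNS,NSY}.
\end{enumerate}

\subsection{The split property}

The following theorem is due to Matsui \cite{Ma} and rests on the area law
\cite{H2}. \emph{Let $\omega$ be a gapped ground state of a spin chain with a
uniformly bounded finite range interaction, and let $x\in\Z$. Then the GNS
representation of $\omega$ is the tensor product of an irreducible
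representation of $\ca((-\infty,x])$ and an irreducible representation of
$\ca((x,\infty))$.}

\begin{thebibliography}{99}

\bibitem{AKLT} I.~Affleck, T.~Kennedy, E.\,H.~Lieb, H.~Tasaki, \emph{Valence
bond ground states in isotropic quantum antiferromagnets}, Comm. Math. Phys.
115 (1988), 477--528.

\bibitem{BDN} S.~Bachmann, W.~Dybalski, P.~Naaijkens, \emph{Lieb--Robinson
bounds, Arveson spectrum and Haag--Ruelle scattering theory for gapped quantum
spin systems}, Ann. Henri Poincar\'e 17 (2016), 1737--1791.

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims,
\emph{Automorphic equivalence within gapped phases of quantum lattice systems},
Comm. Math. Phys. 309 (2012), 835--871.

\bibitem{BR} O.~Bratteli, D.\,W.~Robinson, \emph{Operator algebras and quantum
statistical mechanics 2}, second edition, Springer, 1997.

\bibitem{BHM} S.~Bravyi, M.\,B.~Hastings, S.~Michalakis, \emph{Topological
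quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010),
093512.

\bibitem{Bu} D.~Buchholz, \emph{Harmonic analysis of local operators}, Comm.
Math. Phys. 129 (1990), 631--641.

\bibitem{BPS} D.~Buchholz, M.~Porrmann, U.~Stein, \emph{Dirac versus Wigner.
Towards a universal particle concept in local quantum field theory}, Phys.
Lett. B 267 (1991), 377--381.

\bibitem{DL} C.~D'Antoni, R.~Longo, \emph{Interpolation by type I factors and
the flip automorphism}, J. Funct. Anal. 51 (1983), 361--371.

\bibitem{DG} J.~Derezi\'nski, C.~G\'erard, \emph{Spectral and scattering theory
of spatially cut-off $P(\varphi)_2$ Hamiltonians}, Comm. Math. Phys. 213
(2000), 39--125.

\bibitem{FNW} M.~Fannes, B.~Nachtergaele, R.\,F.~Werner, \emph{Finitely
correlated states on quantum spin chains}, Comm. Math. Phys. 144 (1992),
443--490.

\bibitem{G2} V.~Georgescu, \emph{On the spectral analysis of quantum field
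Hamiltonians}, J. Funct. Anal. 245 (2007), 89--143.

\bibitem{G} V.~Georgescu, \emph{On the essential spectrum of elliptic
differential operators}, arXiv:1705.00379.

\bibitem{GI} V.~Georgescu, A.~Iftimovici, \emph{Localizations at infinity and
essential spectrum of quantum Hamiltonians: I. General theory}, Rev. Math.
Phys. 18 (2006), 417--483.

\bibitem{GJS} J.~Glimm, A.~Jaffe, T.~Spencer, \emph{The Wightman axioms and
particle structure in the $P(\varphi)_2$ quantum field model}, Ann. of Math.
100 (1974), 585--632.

\bibitem{Hae} J.~Haegeman, S.~Michalakis, B.~Nachtergaele, T.\,J.~Osborne,
N.~Schuch, F.~Verstraete, \emph{Elementary excitations in gapped quantum spin
systems}, Phys. Rev. Lett. 111 (2013), 080401.

\bibitem{HS} R.~Hagger, C.~Seifert, \emph{Limit operators techniques on general
metric measure spaces of bounded geometry}, arXiv:1908.01985.

\bibitem{H1} M.\,B.~Hastings, \emph{Solving gapped Hamiltonians locally}, Phys.
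Rev. B 73 (2006), 085115.

\bibitem{H2} M.\,B.~Hastings, \emph{An area law for one-dimensional quantum
systems}, J. Stat. Mech. (2007), P08024.

\bibitem{HW} M.\,B.~Hastings, X.-G.~Wen, \emph{Quasiadiabatic continuation of
quantum states: the stability of topological ground-state degeneracy and
emergent gauge invariance}, Phys. Rev. B 72 (2005), 045141.

\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, second
edition, Springer, 1976.

\bibitem{Ki} A.~Kitaev, \emph{Anyons in an exactly solved model and beyond},
Ann. Physics 321 (2006), 2--111.

\bibitem{LaS} Y.~Last, B.~Simon, \emph{The essential spectrum of Schr\"odinger,
Jacobi, and CMV operators}, J. Anal. Math. 98 (2006), 183--220.

\bibitem{LS} M.~Lindner, M.~Seidel, \emph{An affirmative answer to a core issue
on limit operators}, J. Funct. Anal. 267 (2014), 901--917.

\bibitem{Ma} T.~Matsui, \emph{Boundedness of entanglement entropy and split
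property of quantum spin chains}, Rev. Math. Phys. 25 (2013), 1350017.

\bibitem{MZ} S.~Michalakis, J.\,P.~Zwolak, \emph{Stability of frustration-free
Hamiltonians}, Comm. Math. Phys. 322 (2013), 277--302.

\bibitem{Mo} J.\,S.~M{\o}ller, \emph{The translation invariant massive Nelson
model: I. The bottom of the spectrum}, Ann. Henri Poincar\'e 6 (2005),
1091--1135.

\bibitem{Mu} M.~M\"uger, \emph{Superselection structure of massive quantum
field theories in $1+1$ dimensions}, Rev. Math. Phys. 10 (1998), 1147--1170.

\bibitem{NSY} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Quasi-locality bounds
for quantum lattice systems. I}, J. Math. Phys. 60 (2019), 061101.

\bibitem{NSY2} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Stability of the bulk
gap for frustration-free topologically ordered quantum lattice systems}, Lett.
Math. Phys. 114 (2024), 24.

\bibitem{SW} R.\,F.~Streater, A.\,S.~Wightman, \emph{PCT, spin and statistics,
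and all that}, Benjamin, 1964.

\bibitem{Y} D.\,A.~Yarotsky, \emph{Quasi-particles in weak perturbations of
non-interacting quantum lattice systems}, arXiv:math-ph/0411042.

\end{thebibliography}

\end{document}
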